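\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\newtheorem*{conj}{Iwasawa's Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_2}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\Tb}{\overline{T}}
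\newcommand{\sbar}{\overline{s}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{On Iwasawa's $\mu=0$ conjecture for icosahedral number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a number field of degree $6$ or $12$ whose Galois closure has group $A_5$.
We prove Iwasawa's conjecture that $\mu=0$ for the cyclotomic $\Z_2$-extension of $K$, with no hypothesis on the signature, ramification or class number of $K$.
The proof rests on a finiteness theorem for the fine Selmer group of every two-dimensional mod $2$ Galois representation over $\Q$ with non-solvable image.
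\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a number field and $p$ a prime number.
Write $p^{e_n}$ for the exact power of $p$ dividing the class number of the $n$-th layer of a $\Z_p$-extension of $L$.
K.~Iwasawa showed that $e_n=\mu p^n+\lambda n+\nu$ for all large $n$, for suitable integers $\mu$, $\lambda$ and $\nu$.
In \cite{Iwa73} he constructed $\Z_p$-extensions with $\mu>0$.
He expected that this never happens for the \emph{cyclotomic} $\Z_p$-extension $L_\cyc$, whose $\mu$-invariant we denote by $\mu_p(L)$.

\begin{conj}
For every number field $L$ and every prime $p$, one has $\mu_p(L)=0$.
\end{conj}

B.~Ferrero and L.~Washington \cite{FW79} proved the conjecture when $L/\Q$ is abelian, and W.~Sinnott \cite{Sin84} gave a second proof.
By \cite{Iwa73}, the vanishing of $\mu_p$ passes to Galois $p$-extensions (of a totally imaginary field, if $p=2$).
Every field reached in this way is solvable over $\Q$.
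Other fields can sometimes be treated using information about the class groups of the first few layers.
We know of no earlier result which, for some prime $p$, covers all fields of a given degree with a given non-solvable Galois group.

In this article we prove such a result for $p=2$.
The condition we need concerns only the permutation module $M_L=\Fb[\Hom(L,\overline\Q)]$ of $G_\Q=\Gal(\overline\Q/\Q)$.

\begin{lthm}\label{thmA}
Let $L$ be a number field.
Suppose that every composition factor of $M_L$ is either one-dimensional, or two-dimensional with non-solvable image.
Suppose also that one of the following holds:
\begin{itemize}
\item $L$ is totally real;
\item complex conjugation acts non-trivially on every two-dimensional composition factor.
\end{itemize}
Then $\mu_2(L)=0$.
\end{lthm}

The isomorphism $A_5\simeq\SL_2(\F_4)$ leads to the following special case.

\begin{lthm}\label{thmB}
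Let $K$ be a number field of degree $6$ or $12$ whose Galois closure over $\Q$ has group $A_5$.
Then $\mu_2(K)=0$.

More generally, let $B/\Q$ be a finite abelian extension, and let $L$ be a subfield of a field obtained from $KB$ by finitely many successive quadratic extensions.
If $K$ is not totally real, or if $L$ is totally real, then $\mu_2(L)=0$.
\end{lthm}

Both statements are deduced from Theorem~\ref{thm:fine}, which says that the fine Selmer group over $\Q_\cyc$ of a non-solvable representation $G_\Q\to\GL_2(\Fb)$ is finite.
Such a representation comes from a newform of weight two, even when it cuts out a totally real field.
In \S~\ref{sec:symbols} we show that the modular symbols of this form at the cusps $a/2^n$ are non-degenerate modulo a prime above $2$.
In \S~\ref{sec:kato} we deduce that Kato's Euler system is non-zero modulo that prime.
One Kolyvagin prime at a time then suffices to bound the fine Selmer group in \S~\ref{sec:fine}.

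\begin{remark}[Relation to earlier work]
The link between Iwasawa's conjecture and fine Selmer groups is due to J.~Coates and R.~Sujatha \cite{CS05}, who used it to pass from class groups to elliptic curves.
We use it in the opposite direction.
Geng and Zhai \cite{GZ} have recently shown that the $\mu$-invariants of an elliptic curve over $\Q$, including the fine one, vanish at all sufficiently large primes.
V.~Pa\c{s}ol and G.~\c{T}urca\c{s} \cite{PT} obtain an averaged version for newforms of weight two.
These arguments bound the size of sums of modular symbols and need $p$ to be large.
For $p=2$ and elliptic curves over $\Q$, whose mod $2$ representations are solvable, see Z.~Lin and M.~Yin \cite{LY}.

The generation of homology by paths between cusps with $p$-power denominators, and its bearing on analytic $\mu$-invariants, were studied by M.~Kim and H.-S.~Sun \cite{KS}.
We do not claim this idea, which underlies \S~\ref{sec:symbols}.
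The local points in \S~\ref{sec:kato} follow the method of T.~Honda \cite{Hon70}, as used by S.~Kobayashi \cite{Kob03}.
The modularity of icosahedral representations into $\SL_2(\F_4)$ was studied by N.~Shepherd-Barron and R.~Taylor \cite{ST97}, and we use the general theorem of \cite{KW09,Kis09}.
\end{remark}

\emph{Outlook}: Iwasawa's conjecture remains open in general, and our method has two limits.
First, it does not treat the quintic fields with group $A_5$, because their permutation modules contain the four-dimensional Steinberg representation.
Second, it uses that $\Z_2^\times/\{\pm1\}$ is a pro-$2$ group.
For $p\ge5$, the argument of \S~\ref{sec:symbols} does not separate the branches indexed by the powers of the Teichm\"uller character.

\section{Notation and Preliminaries}

\subsection{Fine Selmer groups}
From now on $p=2$.
Let $\zeta_m=e^{2\pi i/m}$, and let $\sigma_b$ be the automorphism $\zeta_m\mapsto\zeta_m^b$.
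The $n$-th layer of $\Q_\cyc$ is $\Q_{(n)}=\Q(\zeta_{2^{n+2}})^+$.
We identify $\Gamma=\Gal(\Q_\cyc/\Q)$ with $\Z_2^\times/\{\pm1\}$, write $[b]$ for the class of $b$, and put $t=[5]-1$ and $\Gamma_n=\Gal(\Q_{(n)}/\Q)$.
If $k$ is a finite field of characteristic $2$, then $k[[\Gamma]]=k[[t]]$ and $k[\Gamma_n]=k[t]/(t^{2^n})$.

\begin{definition}
Let $M$ be a finite $k[G_\Q]$-module, and let $S$ be a finite set of primes containing $2$ and the primes where $M$ ramifies.
For $\cK\subseteq\Q_\cyc$, let $G_S(\cK)$ be the Galois group of the maximal extension of $\cK$ unramified outside $S$ and $\infty$.
Set
\[
R(M/\cK)=\ker\Big(H^1(G_S(\cK),M)\longrightarrow\bigoplus_{v\mid S}H^1(\cK_v,M)\Big).
\]
Let $R^+(M/\cK)$ be the subgroup of classes which are also trivial at all real places.
When $\cK=\Q_\cyc$ we write $R(M)$ and $R^+(M)$.
\end{definition}

At an odd place, the completion of $\Q_\cyc$ has no unramified extension of even degree.
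Unramified classes are therefore locally trivial there, and $R(M)$ and $R^+(M)$ do not depend on $S$.
Their finiteness is unaffected by enlarging $k$, so it makes sense for representations over $\Fb$.

\begin{lemma}\label{lem:devissage}
Let $M$ be a finite $k[G_\Q]$-module.
\begin{enumerate}
\item If $R(M')$ is finite for every composition factor $M'$ of $M$, then $R(M)$ is finite.
The same holds for $R^+$ if complex conjugation acts trivially on $M$.
\item If $\dim M=1$, then $R(M)$ is finite.
\item If $\dim M=2$ and complex conjugation acts non-trivially, then $R(M)=R^+(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $0\to M'\to M\to M''\to0$ be exact.
A class in the kernel of $R(M)\to R(M'')$ comes from some $x\in H^1(G_S(\Q_\cyc),M')$.
At each of the finitely many places above $S$, the localization of $x$ lies in the finite image of the local invariants of $M''$.
Hence such classes $x$ lie in finitely many cosets of $R(M')$.
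If complex conjugation acts trivially on $M$, then $H^1(\mathbb R,M')\to H^1(\mathbb R,M)$ is injective, and the same argument applies to $R^+$.

(2) Let $B$ be a totally imaginary abelian field over which $M$ is trivial.
Restriction to $B_\cyc$ has finite kernel and maps $R(M)$ to everywhere unramified homomorphisms $G_{B_\cyc}\to k$.
These form a finite group because $\mu_2(B)=0$ by \cite{FW79}.

(3) Here $M$ is free over $k[\Gal(\C/\mathbb R)]$, so $H^1(\mathbb R,M)=0$.
\end{proof}

\subsection{The newform}\label{sec:newform}
Fix a continuous representation $\rho:G_\Q\to\GL_2(\Fb)$ with non-solvable image $G$.
We have $\GL_2(\Fb)=\SL_2(\Fb)\times\Fb^\times$.
By Dickson's classification, after conjugation
\begin{equation}\label{eq:image}
G=\SL_2(\F_{2^r})\times C,\qquad r\ge2,
\end{equation}
where $C$ is a group of scalars of odd order.
In particular, the field $\Q(\rho)$ cut out by $\rho$ is linearly disjoint from $\Q(\zeta_{2^\infty})$.

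There is no parity condition in characteristic $2$.
By Serre's modularity conjecture, proved in \cite{KW09,Kis09}, the dual $\rho^\vee$ comes from an eigenform of odd level.
It then also comes from weight two and twice that level.
This follows from the argument of \cite{AS86}, since both simple $\F_2[\GL_2(\F_2)]$-modules are summands of $\F_2[\mathbb P^1(\F_2)]$; see also \cite[\S1]{Buz00}.
We may thus fix a newform $f=\sum a_nq^n$ of weight two, character $\varepsilon$ and level
\[
N=N_0\ \text{ or }\ N=2N_0,\qquad N_0\text{ odd},
\]
which gives rise to $\rho^\vee$ modulo a prime $\fp\mid2$ of a number field $E\subset\C$ containing the $a_n$.
Let $\cO$ be the ring of integers of $E_\fp$, let $\varpi\in E$ be a uniformizer, and put $k=\cO/\varpi$.

The character $\varepsilon$ is induced by a character $\varepsilon_0$ modulo $N_0$, and we extend it by zero.
If $N$ is even, then $\varepsilon(2)=0$ and $a_2^2=\varepsilon_0(2)$ by \cite[Theorem~4.6.17]{Miy89}.
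So in all cases \emph{at least one of $a_2$ and $\varepsilon(2)$ is a unit of $\cO$}.

Let $X/\Q$ be the model of $X_1(N)$ which classifies embeddings of $\mu_N$, and let $J$ be its Jacobian.
The curve $X$ has a smooth model over $\Z$ on which the cusp $\infty$ is a section with formal parameter $q$; see \cite[\S9.3]{DI95}.
Put $\omega=f\,dq/q$.
Let $T_0$ be the intersection of $H^1_{\text{\'et}}(X_{\overline\Q},\cO)$ with the $f$-eigenspace of $H^1_{\text{\'et}}(X_{\overline\Q},E_\fp)$.
Set $T=T_0(1)$.
Then $\Tb=T/\varpi T$ is isomorphic to $\rho^\vee$.
As $\Tb$ is irreducible, all stable lattices in $T\otimes\Q$ are homothetic.
By \eqref{eq:image}, $\Tb$ has no non-zero invariants over any abelian field.

\subsection{Modular symbols}
The vectors of $T_0$ fixed by complex conjugation form a saturated submodule of rank one.
Choose a generator $\gamma$ lying in $H^1(X(\C),E)$.
Define $\Omega\in\C^\times$ by requiring that the plus part of the class of $\omega$ be $\Omega\gamma$.
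For cusps $x,y\in\mathbb P^1(\Q)$, put
\[
s(x,y)=\frac1{2\Omega}\Big(\int_x^y\omega+\int_{-x}^{-y}\omega\Big),\qquad s(x)=s(\infty,x).
\]
The function $s(x)$ on $\Q$ is even and has period $1$.
When $N$ is even, we also use the Atkin--Lehner matrix $W=\mat{N_0+1}{1}{N}{2}$, which has determinant $2$.

\begin{lemma}\label{lem:symbols}
The symbol $s$ takes values in $\cO$.
Let $\sbar$ be its reduction modulo $\varpi$.
\begin{enumerate}
\item There is $g\in\Gamma_1(N)$ with $\sbar(0,g0)\neq0$.
\item If $\delta\in\Gamma_0(N)$ has lower right entry $d$, then $s(\delta x,\delta y)=\varepsilon(d)s(x,y)$.
If $N$ is even, then $s(Wx,Wy)=\eta\, s(x,y)$ with $\eta^2=\varepsilon_0(2)$.
\item For $x\in\Q$, we have $s(x/2)+s((x+1)/2)+\varepsilon(2)s(2x)=a_2s(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $x$ and $y$ are $\Gamma_1(N)$-equivalent, then $s(x,y)$ is the value of $\gamma$ on a closed path, so it lies in $\cO$.
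By \eqref{eq:image} and Chebotarev's theorem, there is an odd prime $\ell\equiv1\pmod N$ with $a_\ell\in\cO^\times$.
The Hecke operator $T_\ell$ acts on the cusps of $X$ as multiplication by $\ell+1$.
Hence $(a_\ell-\ell-1)s(x,y)\in\cO$ for all $x,y$, and $s$ is integral.

Part (1) holds because $\gamma$ is not divisible by $\varpi$ in $H^1(X(\C),\cO)$ and $\Gamma_1(N)$ surjects onto $H_1(X(\C),\Z)$.

For (2), let $\delta\in\Gamma_0(N)\cup\{W\}$, and let $\delta^*$ be obtained by changing the signs of the off-diagonal entries.
Then $-\delta x=\delta^*(-x)$, and a direct calculation gives $\delta^{-1}\delta^*\in\Gamma_1(N)$.
Both integrals defining $s$ are therefore multiplied by the eigenvalue of $\delta$ on $f$.
The form $f$ is an eigenvector of $W$ because $\varepsilon$ has odd conductor.
Its eigenvalue satisfies $\eta^2=\varepsilon_0(2)$ because $W^2/2\in\Gamma_0(N)$ has lower right entry $N_0+2$.

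Part (3) is the Hecke relation at $2$.
\end{proof}

\section{Modular symbols at cusps with \texorpdfstring{$2$}{2}-power denominator}\label{sec:symbols}

In this section we show that no open subgroup of $\Z_2^\times$ fixes the function $\sbar$ on $\Z[1/2]/\Z$.
We need the following case of a theorem of L.~Vaserstein \cite{Vas72}; see also \cite{Lie81}.

\begin{theorem}\label{thm:vas}
Let $\Delta$ be the group of matrices in $\SL_2(\Z[1/2])$ which are congruent to $\mat1*01$ modulo $N_0$.
Then $\Delta$ is generated by the matrices $\mat1x01$ and $\mat10{N_0x}1$ with $x\in\Z[1/2]$.
\end{theorem}

\begin{proposition}\label{prop:symbols}
For every $m\ge1$ there are $x\in\Z[1/2]$ and an integer $u\equiv1\pmod{2^m}$ such that $\sbar(ux)\neq\sbar(x)$.
\end{proposition}

\begin{proof}
Suppose that this fails for some $m$.
All calculations below take place in $k$.
For $x\in\Z[1/2]$, let $2^{n(x)}$ be the denominator of $x$.
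Put $s_0=\sbar(0)$.

\emph{Step 1.}
We show that one of the following holds:
\begin{itemize}
\item[(a)] $\sbar$ is constant on $\Z[1/2]$;
\item[(b)] $a_2=1$ in $k$, and $\sbar(x)=\varepsilon(2)^{n(x)}s_0$ on $\Z[1/2]$, where $0^0=1$.
\end{itemize}
By Lemma~\ref{lem:symbols}(3), we may define
\[
v(x)=\sbar(x/2)+\sbar((x+1)/2)=a_2\sbar(x)+\varepsilon(2)\sbar(2x).
\]
If $n(x)\ge m$, then $(x+1)/2\equiv(1+2^{n(x)})x/2\pmod\Z$, so $v(x)=0$.

Assume first that $a_2=0$, so that $\varepsilon(2)\ne0$.
Then $\sbar(y)=0$ whenever $n(y)$ is large.
For $x\notin\Z$, the definition of $v$ expresses $\sbar(2x)$ in terms of values at points with larger denominator.
Descending induction gives $\sbar=0$ on $\Z[1/2]$.

Assume now that $a_2\ne0$.
Since $\sbar(x)+\sbar(x+1)=0$, we have
\[
v(x/2)+v((x+1)/2)=a_2v(x).
\]
Descending induction gives $v(x)=0$ for all $x\notin\Z$.
Thus $\sbar(x)=(\varepsilon(2)/a_2)^{n(x)}s_0$.
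Taking $x=0$ in the last display gives $(a_2+1)(a_2+\varepsilon(2))s_0=0$.
Hence (a) or (b) holds.

\emph{Step 2.}
Define a function $\beta$ on $\mathbb P^1(\Q)$ as follows.
In case (a), let $\beta=0$.
Otherwise, let $\beta(u/w)=\varepsilon(w)s_0$ for coprime integers $u,w$.
In both cases $\beta(\delta y)=\varepsilon(d)\beta(y)$ for $\delta\in\Gamma_0(N)$ with lower right entry $d$.
Put
\[
s'(x,y)=\sbar(x,y)-\beta(y)+\beta(x).
\]
Let $\mathcal N=\Gamma_0(N)$ if $N$ is odd, and $\mathcal N=\Gamma_0(N)\cup\Gamma_0(N)W$ if $N$ is even.
We claim that
\begin{equation}\label{eq:vanish}
s'(\delta x,\delta y)=0\qquad\text{for all }\delta\in\mathcal N\text{ and }x,y\in\Z[1/2].
\end{equation}
For $\delta=1$ this is Step 1.
By Lemma~\ref{lem:symbols}(2), it remains only to treat $\delta=W$ in case (b).
There $\varepsilon_0(2)=a_2^2=1$, and so $\eta=1$.
Write $x=u/2^n$ in lowest terms.
Then
\[
Wx=\frac{(N_0+1)u+2^n}{Nu+2^{n+1}}.
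\]
If $n=0$, the reduced denominator is even, so $\beta(Wx)=0$ while $\beta(x)=s_0$.
If $n\ge1$, the reduced denominator is the odd number $N_0u+2^n$, so $\beta(Wx)=\varepsilon_0(2)^ns_0=s_0$ while $\beta(x)=0$.
Thus $\beta(Wx)=\beta(x)+s_0$ on $\Z[1/2]$.
It follows that $s'(Wx,Wy)=s'(x,y)=0$, which proves \eqref{eq:vanish}.

\emph{Step 3.}
Let $g\in\Delta$.
The denominator of the cusp $g\infty$ is divisible by $N_0$.
Such a cusp is $\Gamma_0(N)$-equivalent to $\infty$ or, when $N$ is even, to $W\infty$.
Hence $g=\delta b$, where $\delta\in\mathcal N$ and $b\in\GL_2(\Z[1/2])$ is upper triangular.
Since $b$ maps $\Z[1/2]$ to itself, \eqref{eq:vanish} gives $s'(g0,gh0)=0$ for every upper triangular generator $h$ in Theorem~\ref{thm:vas}.
The lower triangular generators fix $0$, so the same equality holds for them.
By induction on word length, $s'(0,g0)=0$ for all $g\in\Delta$.

Finally, $\Gamma_1(N)$ is contained in $\Delta$ and fixes $\beta$.
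Thus $\sbar(0,g0)=0$ for all $g\in\Gamma_1(N)$.
This contradicts Lemma~\ref{lem:symbols}(1).
\end{proof}

\section{Kato's Euler system modulo \texorpdfstring{$\varpi$}{the uniformizer}}\label{sec:kato}

\subsection{The zeta elements}
Put $c=6N+1$.
Write $L_{(m)}(f,\chi,s)$ for the twisted $L$-function without its Euler factors at the primes dividing $mN$.

\begin{theorem}[Kato]\label{thm:kato}
For the integers $m\geq 4$ which are divisible by $4$ and prime to $c$, there are classes $z_m\in H^1(\Q(\zeta_m),T)$, unramified outside $2N$, with the following properties.
\begin{enumerate}
\item For a prime $\ell\nmid c$, the corestriction of $z_{m\ell}$ to $\Q(\zeta_m)$ is $z_m$ if $\ell\mid mN$, and is
$(1-a_\ell\ell^{-1}\sigma_\ell^{-1}+\varepsilon(\ell)\ell^{-1}\sigma_\ell^{-2})z_m$ otherwise.
\item The dual exponential of $z_m$ at the places above $2$ is $y_m\omega$, where $y_m\in E\otimes\Q(\zeta_m)$.
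For every character $\chi$ of $(\Z/m)^\times$,
\[
\sum_b\chi(b)\sigma_b(y_m)=
\begin{cases}
(c^2-c\,\overline\chi(c))^2\,L_{(m)}(f,\chi,1)/\Omega&\text{if $\chi$ is even},\\
0&\text{if $\chi$ is odd}.
\end{cases}
\]
\end{enumerate}
\end{theorem}

\begin{proof}
We indicate how this is read off from \cite{Kat04}; the results quoted hold for $p=2$.
The Atkin--Lehner involution identifies Kato's model of $X_1(N)$ with $X$ over $\Q$.
Under it, our $f$-eigenspace is his space $V(f^*)$, where $f^*$ is the complex conjugate form.
His lattice in this space is $\varpi^jT_0$ for some $j\in\Z$.
It is generated by the classes $\delta(f^*,1,\alpha)$ with $\alpha\in\SL_2(\Z)$, by \cite[Theorem~13.6]{Kat04}.
Write $\varpi^j\gamma=\sum n_\alpha\delta(f^*,1,\alpha)$ with $n_\alpha\in E\cap\cO$, and put
\[
z_m=\varpi^{-j}\sum_\alpha n_\alpha\cdot{}_{c,c}z^{(2)}_m(f^*,1,1,\alpha,\mathrm{prime}(mN)).
\]
The elements on the right are defined in \cite[(8.1.3)]{Kat04} and have coefficients in $\varpi^jT$.
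So $z_m$ has coefficients in $T$.
Part (1) is \cite[Proposition~8.12]{Kat04}.
Part (2) follows from \cite[Theorems~9.7 and~6.6(1)]{Kat04}, because $\gamma^+=\gamma$ and $\gamma^-=0$.
\end{proof}

Corestriction from $\Q(\zeta_m)$ to $\Q(\zeta_m)^+$ would lose a factor of $2$.
We descend the classes instead.

\begin{lemma}\label{lem:descent}
Each $z_m$ is the restriction of a unique class $z_m^+\in H^1(\Q(\zeta_m)^+,T)$.
These classes satisfy the relations of Theorem~\ref{thm:kato}(1).
\end{lemma}

\begin{proof}
Let $m_0$ be the odd part of $m$.
The sequence $w=((1-\sigma_{-1})z_{2^nm_0})_{n\ge2}$ is norm-compatible.
By Theorem~\ref{thm:kato}(2), all its terms have dual exponential zero.

Invert $2$, extend scalars, and decompose $w$ according to the characters $\psi$ modulo $m_0$.
The component $w_\psi$ lies in the Iwasawa cohomology over $\Q(\zeta_{2^\infty})$ of a twist of $f$.
This module is free of rank one over the Iwasawa algebra of $\Z_2^\times$ with $2$ inverted, by \cite[Theorem~12.4(2)]{Kat04}.
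By \cite[Theorem~12.5(1)]{Kat04} and Rohrlich's non-vanishing theorem \cite{Roh84}, a generator has non-zero dual exponential at all but finitely many characters of finite order.
The coordinate of $w_\psi$ vanishes at all these characters, so $w_\psi=0$.

The groups $H^1(\Q(\zeta_m),T)$ are torsion-free, because $\Tb$ has no invariants over $\Q(\zeta_m)$.
Hence $w=0$, and $z_m$ is fixed by $\sigma_{-1}$.
As $T$ has no invariants either, restriction identifies $H^1(\Q(\zeta_m)^+,T)$ with the classes fixed by $\sigma_{-1}$.
This identification commutes with corestriction, since $\Q(\zeta_m)=\Q(\zeta_m)^+(i)$ for all our $m$.
\end{proof}

The classes $z_m^+$, for $m$ with odd part prime to $cN$, thus define an Euler system for $T$ in the sense of \cite[Definition~2.1.1]{Rub00}.
Only real fields are needed there, since the ray class field of $\Q$ modulo $\ell$ is $\Q(\zeta_\ell)^+$.
We write
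\[
\xi_n\in H^1(\Q_{(n)},\Tb)
\]
for the reduction of $z^+_{2^{n+2}}$.

\subsection{Local points}
Let $u$ be a variable, and put $b_j=a_{2^j}$.
Define
\[
\Phi(u)=\sum_{n\ge1}\frac{a_n}nu^n,\qquad
h(u)=(1+u)^5-2(1+u)^3+(1+u),
\]
and, for $n\ge2$,
\[
D_n=\sum_{j=0}^{n-1}\frac{b_j}{2^j}\otimes\zeta_{2^n}^{2^j}\ \in E\otimes\Q(\zeta_{2^n}).
\]

\begin{lemma}\label{lem:honda}
There are $e_1,e_2,\ldots\in\cO$ such that, for all $n\geq2$ and all odd $b$,
\[
\sigma_b(\sigma_5-2\sigma_3+1)D_n=\sum_{r\ge1}e_r\,\Phi\big((\zeta_{2^n}^b-1)^r\big)
\quad\text{in }E_\fp\otimes_{\Q_2}\Q_2(\zeta_{2^n}).
\]
\end{lemma}

\begin{proof}
Let $\varphi$ and $\varphi_0$ be the $E_\fp$-linear substitutions $u\mapsto(1+u)^2-1$ and $u\mapsto u^2$.
Put
\[
\cD=1-\tfrac{a_2}2\varphi+\tfrac{\varepsilon(2)}2\varphi^2,\qquad
\cD_0=1-\tfrac{a_2}2\varphi_0+\tfrac{\varepsilon(2)}2\varphi_0^2,\qquad
H=\sum_{j\ge0}\frac{b_j}{2^j}\varphi^j(h).
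\]
The polynomial $h$ is divisible by $u^2$, and $2^{-j}\varphi^j(u)$ tends to $\log(1+u)$.
So the sum defining $H$ converges uniformly on every closed disc of radius less than $1$.
We have $H(0)=0$, and $H(\zeta_{2^n}^b-1)$ is the left-hand side of the lemma.
The identity $\sum b_jY^j=(1-a_2Y+2\varepsilon(2)Y^2)^{-1}$ gives $\cD H=h$.

The operator $\partial=(1+u)\,d/du$ satisfies $\partial\varphi=2\varphi\partial$.
Hence $\partial H=\sum b_j\varphi^j(\partial h)$ has coefficients in $\cO$, and we may write $H=\sum h_nu^n/n$ with $h_n\in\cO$.
If $A\equiv B\pmod2$ in $u\Z[u]$, then $A^n\equiv B^n\pmod{2n\Z_2[u]}$.
Therefore $\varphi^iH\equiv\varphi_0^iH\pmod{2\cO[[u]]}$ for $i=1,2$, and so $\cD_0H\in u\cO[[u]]$.

The Hecke relations give $\cD_0\Phi=\sum_{n\text{ odd}}a_nu^n/n$.
Thus $\cD_0(\Phi(u^r))\in u^r+u^{r+1}\cO[[u]]$, and these series form a topological basis of $u\cO[[u]]$.
Write $\cD_0H=\sum e_r\cD_0(\Phi(u^r))$ with $e_r\in\cO$.
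Since $\cD_0$ is injective on $uE_\fp[[u]]$, we get $H=\sum e_r\Phi(u^r)$.
Now evaluate at $u=\zeta_{2^n}^b-1$.
\end{proof}

\begin{lemma}\label{lem:pairing}
Let $n\geq 2$, and let $\Tr$ be the trace from $E_\fp\otimes\Q_2(\zeta_{2^n})$ to $E_\fp$.
If $z_{2^n}$ is divisible by $\varpi$, then $\Tr(y_{2^n}\Phi(x))\in\varpi\cO$ for every $x$ in the maximal ideal of $\Z_2[\zeta_{2^n}]$.
\end{lemma}

\begin{proof}
Let $P\in X(\Q_2(\zeta_{2^n}))$ be the point with parameter $q=x$.
By the N\'eron mapping property, the Abel--Jacobi map sends the formal neighbourhood of $\infty$ to the formal group of the N\'eron model of $J$.
Its composite with the logarithm attached to $\omega$ is the power series with differential $\omega$ and constant term $0$, which is $\Phi$.
So the logarithm of $(P)-(\infty)$ along $\omega$ is $\Phi(x)$.

We have $T\subset\Hom(T_2J,\cO(1))$.
Local duality therefore pairs $z_{2^n}$ with the Kummer class of $(P)-(\infty)$, and by hypothesis the result lies in $\varpi\cO$.
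The Kummer map is the composite of the logarithm and the Bloch--Kato exponential \cite[Examples~3.10.1 and~3.11]{BK90}.
By the definition of the dual exponential, the pairing equals $\pm\Tr(y_{2^n}\Phi(x))$.
\end{proof}

\subsection{Non-vanishing}

\begin{proposition}\label{prop:nonzero}
There is an integer $e\ge1$ such that $t^{2^n-e}\xi_n\ne0$ for all large $n$.
\end{proposition}

\begin{proof}
It suffices to find one $n_0$ with $\xi_{n_0}\ne0$.
Indeed, for $n\geq n_0$ the element $t^{2^n-2^{n_0}}$ of $k[\Gamma_n]$ is the norm from $\Q_{(n)}$ to $\Q_{(n_0)}$.
It maps $\xi_n$ to the restriction of $\xi_{n_0}$, and restriction is injective.
So we may take $e=2^{n_0}$.

Suppose then that all $\xi_n$ vanish, so that every $z_{2^n}$ is divisible by $\varpi$.
For $n\geq2$, consider the even functions
\[
\theta_n(b)=s(b/2^n),\qquad P_n(b)=\Tr(y_{2^n}\,\sigma_bD_n)
\]
on $(\Z/2^n)^\times$.
Let $[a]\in\Gamma$ act on such functions by $([a]\theta)(b)=\theta(ab)$.

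Let $\chi$ be a non-trivial even character modulo $2^n$.
Let $2^m$ be its conductor and $\tau(\overline\chi)$ its primitive Gauss sum.
The sum $\sum_b\overline\chi(b)\zeta_{2^n}^{br}$ equals $2^{n-m}\chi(r')\tau(\overline\chi)$ if $r=2^{n-m}r'$ with $r'$ odd, and is zero otherwise.
Applying this to $D_n$ and to the $q$-expansion of $f$ gives
\[
\sum_b\overline\chi(b)\sigma_bD_n=b_{n-m}\tau(\overline\chi),\qquad
\sum_b\overline\chi(b)\theta_n(b)=b_{n-m}\tau(\overline\chi)\frac{L(f,\chi,1)}\Omega .
\]
We also have
\[
\sum_b\overline\chi(b)P_n(b)=\Big(\sum_b\chi(b)\sigma_by_{2^n}\Big)\Big(\sum_b\overline\chi(b)\sigma_bD_n\Big).
\]
Put
\[
U=(c^2-c[c]^{-1})^2\prod_{\ell\mid N_0}(1-a_\ell\ell^{-1}[\ell])\in\cO[\Gamma].
\]
By Theorem~\ref{thm:kato}(2), the functions $P_n$ and $U\theta_n$ have the same Fourier coefficient at every non-trivial even character.
They therefore differ by a constant.
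The operator $[5]-2[3]+[1]$ kills constants, so
\[
U'\theta_n=([5]-2[3]+[1])P_n,\qquad\text{where }U'=([5]-2[3]+[1])U.
\]
By Lemmas~\ref{lem:honda} and~\ref{lem:pairing}, the right-hand side takes values in $\varpi\cO$.

The elements $[5]$, $[c]$ and $[\ell]$ of $\Gamma$ are non-trivial.
Hence each factor of $U'$ has non-zero image in the discrete valuation ring $k[[t]]$.
The image of $U'$ thus divides $t^{2^j}=[5^{2^j}]-1$ for some $j$, which does not depend on $n$.
It follows that $\theta_n\bmod\varpi$ is fixed by $1+2^{j+2}\Z_2$ for every $n$.
This contradicts Proposition~\ref{prop:symbols}.
\end{proof}

\section{Finiteness of the fine Selmer group}\label{sec:fine}

We keep the notation of \S~\ref{sec:newform}, and take $S$ to be the set of primes dividing $2N$.
The module $\Tb^\vee=\Hom_k(\Tb,k)$ is the Cartier dual of $\Tb$, and it realizes $\rho$.

\subsection{Kolyvagin primes}
Call a prime $\ell\nmid2cN$ an \emph{$n$-Kolyvagin prime} if it splits completely in $\Q_{(n)}(i)$ and its Frobenius acts on $\Tb$ as a non-trivial unipotent element.
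For such $\ell$ and $M\in\{\Tb,\Tb^\vee\}$, put
\[
H^1_{\mathrm{ur}}(M)=\bigoplus_{v\mid\ell}H^1_{\mathrm{ur}}(\Q_{(n),v},M),\qquad
H^1_{\mathrm s}(M)=\bigoplus_{v\mid\ell}H^1(\Q_{(n),v},M)/H^1_{\mathrm{ur}}(\Q_{(n),v},M).
\]
Each summand is one-dimensional, so both modules are free of rank one over $k[\Gamma_n]$.
Local duality gives a perfect $\Gamma_n$-invariant pairing between $H^1_{\mathrm s}(\Tb)$ and $H^1_{\mathrm{ur}}(\Tb^\vee)$.

\begin{proposition}\label{prop:derivative}
Let $\ell$ be an $n$-Kolyvagin prime.
There is a class $\kappa\in H^1(\Q_{(n)},\Tb)$, unramified at all finite places not dividing $2N\ell$, whose image in $H^1_{\mathrm s}(\Tb)$ corresponds to $\loc_\ell\xi_n$ under a $k[\Gamma_n]$-isomorphism $H^1_{\mathrm{ur}}(\Tb)\simeq H^1_{\mathrm s}(\Tb)$.
\end{proposition}

\begin{proof}
Apply \cite[Theorems~4.5.1 and~4.5.4]{Rub00} to the Euler system of Lemma~\ref{lem:descent}, over the field $\Q_{(n)}$ and with modulus $\varpi$.
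The prime $\ell$ is allowed there: it splits in $\Q_{(n)}$, the degree of $\Q(\zeta_\ell)^+$ is even, and the Euler polynomial is $(1-x)^2$ modulo $\varpi$.
Up to sign, the finite--singular comparison map at each $v\mid\ell$ is
\[
\mathrm{Fr}_v^{-1}-1:\Tb/(\mathrm{Fr}_v-1)\Tb\longrightarrow\Tb^{\mathrm{Fr}_v=1}.
\]
It is an isomorphism because $\mathrm{Fr}_v$ is unipotent and non-trivial.
\end{proof}

\begin{lemma}\label{lem:cheb}
Let $x\in H^1(G_S(\Q_{(n)}),\Tb)$ and $x'\in H^1(G_S(\Q_{(n)}),\Tb^\vee)$ satisfy $tx\ne0$ and $tx'\ne0$.
Then there is an $n$-Kolyvagin prime $\ell$ with $\loc_\ell x\ne0$ and $\loc_\ell x'\ne0$.
\end{lemma}

\begin{proof}
Let $F=\Q(\rho)\Q_{(n)}(i)$.
By \eqref{eq:image}, $\Gal(F/\Q)=G\times\Z/2\times\Gamma_n$, and the last factor acts trivially on $\Tb$.
So $t$ kills $H^1(\Gal(F/\Q_{(n)}),\Tb)$.
It follows that $x$ restricts to a non-zero homomorphism $G_F\to\Tb$.
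Its image $I$ is an additive subgroup stable under $G$.

The $\F_2$-span of $\SL_2(\F_{2^r})$ is the full matrix algebra over $\F_{2^r}$.
Hence $I$ is an $\F_{2^r}$-vector space which is not contained in any $k$-line.
Choose $\tau\in G_{\Q(\zeta_{2^\infty})}$ acting on $\Tb$ as a non-trivial unipotent element.
The image of $I$ in $\Tb/(\tau-1)\Tb$ has at least $2^r\ge4$ elements.
For $g\in G_F$, a cocycle representing $x$ satisfies
\[
x(\tau g)\equiv x(\tau)+x(g)\pmod{(\tau-1)\Tb}.
\]
So the set of $g\in G_F$ with $x(\tau g)\in(\tau-1)\Tb$ has Haar measure at most $1/4$.
The same is true for $x'$.
Choose $g$ outside both sets.
By Chebotarev's theorem, there is a prime $\ell\nmid 2cN$ with a Frobenius element equal to $\tau g$ on a finite Galois extension of $\Q$ which contains $F$ and trivializes $x$ and $x'$.
This prime has the required properties.
\end{proof}

\subsection{The finiteness theorem}

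\begin{theorem}\label{thm:fine}
Let $\rho:G_\Q\to\GL_2(\Fb)$ be continuous with non-solvable image.
Then $R^+(\rho)$ is finite.
If complex conjugation has non-trivial image under $\rho$, then $R(\rho)$ is finite.
\end{theorem}

\begin{proof}
Let $e$ be as in Proposition~\ref{prop:nonzero}.
We claim that $t^{e+1}$ kills $R^+(\Tb^\vee/\Q_{(n)})$ for all large $n$.
Suppose that some $y$ in this group has $t^{e+1}y\ne0$.
Apply Lemma~\ref{lem:cheb} to $x=t^{2^n-e-1}\xi_n$ and $x'=t^ey$.
We obtain an $n$-Kolyvagin prime $\ell$ with
\begin{equation}\label{eq:loc}
t^{2^n-e-1}\loc_\ell\xi_n\ne0,\qquad t^e\loc_\ell y\ne0.
\end{equation}
By the first condition, the submodule generated by $\loc_\ell\xi_n$ contains $t^eH^1_{\mathrm{ur}}(\Tb)$.
If $\kappa$ is the class of Proposition~\ref{prop:derivative}, the image of $k[\Gamma_n]\kappa$ in $H^1_{\mathrm s}(\Tb)$ therefore contains $t^eH^1_{\mathrm s}(\Tb)$.

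Let $\kappa'\in k[\Gamma_n]\kappa$.
By the global reciprocity law, the local pairings of $\kappa'$ and $y$ add up to zero.
The terms above $S$ and $\infty$ vanish because $y$ is trivial there.
At the other places not dividing $\ell$, both classes are unramified, so those terms vanish as well.
Hence $\loc_\ell y$ is orthogonal to $t^eH^1_{\mathrm s}(\Tb)$.
The involution of $k[\Gamma_n]$ multiplies $t$ by a unit, so $t^e\loc_\ell y=0$.
This contradicts \eqref{eq:loc} and proves the claim.

The group $R^+(\Tb^\vee)$ is the direct limit of the groups $R^+(\Tb^\vee/\Q_{(n)})$, so it is killed by $t^{e+1}$.
Its $t$-torsion is contained in
\[
H^1(G_S(\Q_\cyc),\Tb^\vee)^\Gamma=H^1(G_S(\Q),\Tb^\vee),
\]
which is finite.
Hence $R^+(\Tb^\vee)$ is finite.
The last assertion follows from Lemma~\ref{lem:devissage}(3).
\end{proof}

\section{Class numbers and examples}

\subsection{Proofs of the main results}

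\begin{proof}[Proof of Theorem~\ref{thmA}]
We regard $M_L$ as a module over a finite field $k$ over which all its composition factors are defined.
If $L$ is totally real, complex conjugation acts trivially on $M_L$.
Then $R^+(M_L)$ is finite by Theorem~\ref{thm:fine} and Lemma~\ref{lem:devissage}.
In the other case, the same two results show that the larger group $R(M_L)$ is finite.

Let $Y$ be the Galois group over $L_\cyc$ of the maximal abelian pro-$2$ extension which is unramified at all places, including the infinite ones.
Let $Y'$ be its quotient by the decomposition groups above $S$.
By Shapiro's lemma, $\Hom(Y',k)$ embeds in $R^+(M_L)$, so $Y'/2Y'$ is finite.
There are finitely many places of $L_\cyc$ above $S$, and each has a procyclic decomposition group in $Y$.
Thus $Y/2Y$ is finite, which means that $\mu_2(L)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The simple modules of $A_5\simeq\SL_2(\F_4)$ over $\Fb$ are the trivial module, the natural module $V$, its Frobenius twist $V'$, and the Steinberg module $V\otimes V'$.
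The last one is projective.
An element of order $5$ acts on it with the four primitive fifth roots of unity as eigenvalues, and so fixes no non-zero vector.

The subgroup $H\subset A_5$ fixing $K$ has order $10$ or $5$.
By Frobenius reciprocity, $\Hom_{A_5}(V\otimes V',M_K)=0$.
Since $V\otimes V'$ is projective, it is not a composition factor of $M_K$.
All composition factors of $M_K$ are therefore among $1$, $V$ and $V'$.

The module $M_{KB}$ is a summand of $M_K\otimes M_B$.
Its composition factors are thus characters and twists of $V$ and $V'$ by characters.
If $L_2/L_1$ is quadratic, then $M_{L_2}$ is an extension of $M_{L_1}$ by itself.
If $L_1\subseteq L_2$ is any inclusion, then $M_{L_1}$ is a quotient of $M_{L_2}$.
So the composition factors of $M_L$ have the same form.

The twists of $V$ and $V'$ have non-solvable image.
If $K$ is not totally real, complex conjugation is an involution in $A_5$, and it acts non-trivially on all of them.
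Theorem~\ref{thmA} now gives the second assertion.
The first is the case $L=K$, where one of the two alternatives always holds.
\end{proof}

\subsection{Examples}

\begin{example}
Every quintic polynomial over $\Q$ with Galois group $A_5$ determines a sextic field $K$ as in Theorem~\ref{thmB}, namely the fixed field of a dihedral subgroup of order $10$.
For $x^5+20x+16$, which has only one real root, $K$ is not totally real.
Hence $\mu_2(K(\zeta_m))=0$ for every $m$.
The same holds after adjoining any finite number of nested square roots to $K(\zeta_m)$.
\end{example}

\begin{example}
Let $A/\Q$ be an abelian surface with multiplication by $\Z[(1+\sqrt5)/2]$ defined over $\Q$.
Suppose that $G_\Q$ acts on $A[2]$ through the full group $\SL_2(\F_4)$ and that $\Q(A[2])$ is not totally real.
Let $B$ be any abelian number field.
By Theorem~\ref{thm:fine} and Lemma~\ref{lem:devissage}(1), the group $R(A[2]\otimes_{\F_4}M_B)$ is finite.

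A $2$-torsion class in the fine Selmer group of $A[2^\infty]$ over $B_\cyc$ lifts to $H^1(G_S(B_\cyc),A[2])$, with localizations above $S$ lying in a fixed finite group.
So there are only finitely many such classes.
The dual fine Selmer group of $A$ over $B_\cyc$ is therefore finitely generated over $\Z_2$.
This is the analogue for $A$ and $p=2$ of Conjecture~A in \cite{CS05}.
\end{example}

\end{document}
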